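\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dbar}{\bar\partial}
\newcommand{\M}{\mathcal M}
\newcommand{\Z}{\mathcal Z}
\newcommand{\F}{\mathcal F}
\newcommand{\T}{\mathcal T}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[The NV equation at critical regularity]{Well-posedness and non-uniqueness for the Novikov-Veselov equation at critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Novikov-Veselov equation (NV) is an integrable dispersive flow in the plane, with critical Sobolev index $-1$. It is locally well-posed in $H^s$ for $s>-1$. At the critical level, only zero energy data with a nonnegative Schr\"odinger operator have been considered.

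In this article we study the endpoint at every energy, for large real data with no sign condition. We prove that NV is the image of an analytic local flow on $H^1$ under a discounted Miura map $H^1\to H^{-1}+L^1$. This map is not injective, and the potential does not determine its own evolution. Every smooth datum, including zero, gives rise to a continuum of solutions in $C_tH^{-1}$, each of them a limit of smooth solutions.

A convex duality argument characterizes the range of the map and selects a canonical solution. This solution depends continuously on the data once a single scalar functional is added to the topology. As a byproduct we disprove, and then repair, a continuity statement of Nachman, Perry and Tataru.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Novikov-Veselov equation (NV) extends KdV to two dimensions. Its Lax operator is $H_q=-\Delta+q$, taken at a fixed energy $E$. Recently Nachman, Perry and Tataru \cite{NPT} proved large data global well-posedness in $L^2$ for the modified equation (mNV). They used this to construct NV solutions in the scale invariant space $\dot H^{-1}+L^1$ when $E=0$ and $H_q\ge0$. Without these two restrictions, Chapouto, Correia and Ramos \cite{CCR} proved local well-posedness in $H^s$ for all $s>-1$.

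Our goal is to understand the critical problem in general. The answer has three parts:
\begin{itemize}
\item NV is locally well-posed at critical regularity, for all energies and large data. However, its state is a function $\phi\in H^1$ which carries more information than the potential $q$.
\item In terms of $q$ alone the problem is ill-posed, and uniqueness fails even among limits of smooth solutions.
\item One solution is canonical, and a scalar condition ensures that approximations converge to it.
\end{itemize}

\subsection{The NV flow and the Miura map}
We write $z=x+iy$, $\partial=\frac12(\partial_x-i\partial_y)$, $\dbar=\frac12(\partial_x+i\partial_y)$, and $B=\dbar^{-1}\partial$, $\bar B=\partial^{-1}\dbar$. For $E\in\R$, the NV equation for a real function $q$ reads
\begin{equation}\label{NV}
q_t+(\partial^3+\dbar^3)q=\frac34\Big(\partial\big((q-E)Bq\big)+\dbar\big((q-E)\bar Bq\big)\Big),\qquad q(0)=q_0 .
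\end{equation}
By a \emph{smooth solution} we mean one in $C^1(I;H^\infty)$, where $I$ is an interval and $H^\infty=\bigcap_sH^s(\R^2)$. All potentials, and all functions $\phi,\varphi$ below, are real.

Bogdanov's Miura map \cite{Bo}, written in terms of a primitive $\varphi$ of the mNV variable $u=2\dbar\varphi$, is
\[
\M_0(\varphi)=\Delta\varphi+|\nabla\varphi|^2=e^{-\varphi}\Delta e^{\varphi}.
\]
Its range contains only potentials with $H_q\geq0$. To remove this constraint we use the \emph{discounted Miura map}
\begin{equation}\label{M}
\M(\phi)=\Delta\phi+|\nabla\phi|^2-\phi .
\end{equation}
It is a bijection of $H^\infty$ (Lemma~\ref{l:smooth}), so it is a change of unknown for all smooth solutions.

\subsection{Scaling and criticality}
Equation \eqref{NV} is invariant under $q\to\lambda^2q(\lambda^3t,\lambda z)$, $E\to\lambda^2E$. The critical spaces and their Miura counterparts are
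\[
\M_0:\dot H^1\to\dot\Z:=\dot H^{-1}+L^1,\qquad \M:H^1\to\Z:=H^{-1}+L^1 .
\]
A new phenomenon appears exactly at this regularity. Near the origin, $\varphi=\log\log(1/|z|)$ belongs to $H^1$ and satisfies $\M_0(\varphi)=0$ in the sense of distributions. The Dirac mass in $\Delta e^\varphi$ disappears on division by $e^\varphi$. One may think of $\varphi$ as recording a point interaction which the potential does not see. We will show that the NV flow does see it.

\subsection{The main theorems}
In the variable $\phi$, NV becomes equation \eqref{phi} below. The solution space $X\subset C_tH^1$ is defined in Section~\ref{s:pre}.

\begin{theorem}\label{t:lwp}
For every $E\in\R$, equation \eqref{phi} is locally well-posed for all data $\phi_0\in H^1(\R^2)$, in the following sense.
\begin{description}
\item[(i) Existence and uniqueness] There is a unique maximal solution $\phi$, on an open interval $I\ni0$, which lies in $X(I')$ for all compact $I'\subset I$.
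\item[(ii) Analytic dependence] For each compact interval $I'\subset I$, the data to solution map is defined and real analytic from an $H^1$ neighbourhood of $\phi_0$ to $X(I')$.
\item[(iii) Smooth data] If $\phi_0\in H^\infty$, then $q=\M(\phi)$ is the unique maximal smooth solution of \eqref{NV} with data $\M(\phi_0)$.
\item[(iv) Rough data] In general $q=\M(\phi)\in C(I;\Z)\cap L^2_{loc}(I;H^{-1})$. Both $q$ and $Bq$ lie in $L^2_{loc}(I\times\R^2)$, and \eqref{NV} holds in the sense of distributions.
\item[(v) Separation] If $\phi_0\ne\tilde\phi_0$, then $q(t)\neq\tilde q(t)$ for almost every $t$ at which both solutions are defined.
\end{description}
\end{theorem}

A general global result is impossible, as smooth solutions can blow up \cite{TT}. By (v), no information in $\phi_0$ is redundant. This leads to our second result.

\begin{theorem}\label{t:non}
Let $E\in\R$ and $q_0\in H^\infty$, and suppose that the smooth solution exists on $[-T,T]$. Then \eqref{NV} has a family of distributional solutions
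\[
q^a\in C([-T,T];H^{-1}),\qquad q^a(0)=q_0,\qquad a\in\R^2 .
\]
At almost every time, any two of them differ from each other and from the smooth solution. Each $q^a$ is the limit in $C([-T,T];H^{-1})$ of a sequence of smooth solutions.
\end{theorem}

Thus the smooth data to solution map is discontinuous in $H^{-1}$ at every point, even with values in distributions. The range $s>-1$ in \cite{CCR} is therefore optimal. This is in contrast with KdV, which is well-posed in $H^{-1}(\R)$ \cite{KV}.

It remains to decide which potentials are covered by Theorem~\ref{t:lwp}, and which solution to assign to them. Let
\[
\ell(s)=se^{2s}-\tfrac12(e^{2s}-1)\ge0,\qquad k(s)=\tfrac12(e^{2s}-1)-s\ge0,
\]
and define
\begin{gather*}
J_q(f)=\int \big(e^{2f}|\nabla f|^2+\ell(f)\big)+\langle q,e^{2f}-1\rangle,\qquad \Lambda(q)=-\inf_{f\in C_c^\infty}J_q(f),\\
\F(\phi)=\int\big(|\nabla\phi|^2+k(\phi)\big).
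\end{gather*}
Here $J_q$ is a free energy for $H_q$ in the state $e^f$. The functional $\Lambda$ takes values in $[0,\infty]$. It is convex, translation invariant, and lower semicontinuous for convergence in distributions.

\begin{theorem}\label{t:can}
Let $q_0\in\Z$.
\begin{description}
\item[(i) Range] We have $q_0\in\M(H^1)$ if and only if $\Lambda(q_0)<\infty$. In that case $\Lambda(q_0)=\min\{\F(\phi):\M(\phi)=q_0\}$, and the minimizer $\phi_0$ is unique. We call the corresponding solution of \eqref{NV} \emph{canonical}.
\item[(ii) Continuous dependence] Suppose that $q_{0,n}\in\Z$ and
\begin{equation}\label{top}
q_{0,n}\to q_0\ \text{ in distributions},\qquad \Lambda(q_{0,n})\to\Lambda(q_0)<\infty .
\end{equation}
Then the canonical solutions converge in $C(I';\Z)$, for each compact subinterval $I'$ of the lifespan of $\phi_0$.
\item[(iii) Consistency] For data in $H^\infty$ the canonical solution is the smooth one. If $\Lambda(q_0)<\infty$, the mollifications of $q_0$ by any nonnegative $C_c^\infty$ approximate identity satisfy \eqref{top}.
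\item[(iv) Admissible data] $\Lambda$ is finite and continuous on $H^s$ for $s>-1$. It is finite if $q_0\in\dot\Z$ and $H_{q_0}+W\ge0$ for some $W\in L^1\cap L^\infty$. If $q_0$ has compact support, then $\Lambda(q_0)<\infty$ if and only if $H_{q_0}$ is bounded below.
\end{description}
\end{theorem}

Operator inequalities are meant in the sense of quadratic forms on $C_c^\infty$. We remark that the non-minimizing points of $H^1$ cannot be discarded from the phase space. We will see that along any solution $\phi(t)$ is the minimizer for almost every $t$. Hence every point of $H^1$ is reached in finite time from minimizers.

\subsection{Nonnegative Schr\"odinger operators}
In the setting of \cite{NPT} we obtain the following global statement.

\begin{theorem}\label{t:glob}
Let $E=0$, and let $\mathcal P=\{q\in\dot\Z: H_q\ge0\}$.

a) We have $\mathcal P=\M_0(\dot H^1)$, and $\Lambda$ is finite on $\mathcal P$. For $q_0\in\mathcal P$ the canonical solution has an extension $q\in C(\R;\dot\Z)$ with the following property. If $q_{0,n}\in\mathcal P\cap H^\infty$ converge to $q_0$ in $\dot\Z$ and $\Lambda(q_{0,n})\to\Lambda(q_0)$, then the smooth solutions are global and converge to $q$ in $C([-T,T];\dot\Z)$ for all $T$.

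b) The condition on $\Lambda$ cannot be omitted, even when $q_0\in C_c^\infty$. Moreover, $\M_0$ is not injective on $\dot H^1$ modulo constants.
\end{theorem}

Part (b) contradicts Theorem 6.1, and the continuous extension asserted in Theorem 1.5, of the November 2025 version of \cite{NPT}. In the proof of Theorem 6.1 there, an exponential weight is lost in the conjugation step. That theorem also enters the proof of $\mathcal P=\M_0(\dot H^1)$ in \cite{NPT}, so we give an independent one. The main result of \cite{NPT}, on mNV, is not affected, and we use it to prove Theorem~\ref{t:glob}.

\subsection{Prior results}
The equation was introduced in \cite{NV}. At zero energy, global solutions for regular localized data with $H_q\ge0$ were obtained through inverse scattering by Perry \cite{P} and Music-Perry \cite{MP}.

On the PDE side, Angelopoulos \cite{An} proved local well-posedness for $s>\frac12$ and failure of $C^2$ dependence for $s<-1$. Kazeykina-Mu\~noz \cite{KM} treated nonzero energies. Adams-Gr\"unrock \cite{AG} reached $s>-\frac34$ at zero energy, and \cite{CCR} reached $s>-1$ by means of a gauge transform. Our trilinear estimate is a version of those of Schottdorf \cite{S} and \cite{NPT} for mNV. We include a short proof which applies at all energies.

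Double logarithms are the classical source of irregular solutions to elliptic problems with quadratic gradient terms, see Frehse \cite{Fr}. The resulting non-uniqueness, parametrized by measures on sets of zero capacity, was studied by Abdellaoui-Dall'Aglio-Peral \cite{ADP}. The defect measure in Section~\ref{s:range} is of the type found by Cioranescu-Murat \cite{CM}. Mollification of a nonnegative form, followed by a weak limit, was used by Jaye-Maz'ya-Verbitsky \cite{JMV}. Zero energy scattering data for point potentials were computed by Grinevich-Novikov \cite{GN}.

\subsection{An outline of the paper}
Section~\ref{s:pre} contains the linear and bilinear estimates. In Section~\ref{s:miura} we derive the equation for $\phi$. It consists of the mNV equation and a remainder, which involves the inverse of the linearized Miura map. In Section~\ref{s:lwp} we show that this remainder is perturbative and prove Theorem~\ref{t:lwp}. Section~\ref{s:range} is purely elliptic and gives Theorem~\ref{t:can}. The last two sections contain the proofs of Theorems~\ref{t:non} and \ref{t:glob}.

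\section{Preliminaries}\label{s:pre}

Implicit constants may depend on $E$. We write $u_\lambda=P_\lambda u$, $\lambda=1,2,4,\dots$, for an inhomogeneous Littlewood-Paley decomposition. The notation $\mu\ll\lambda$ means $\mu\le c\lambda$ with $c=c(E)$ small. Translations are denoted by $\tau_h$.

By Trudinger's inequality, the exponentials of a bounded set in $H^1_{loc}$ are bounded in $L^p_{loc}$ for all $p<\infty$. Also, $\phi\mapsto e^\phi-1$ maps bounded sets of $H^1$ to bounded sets of $L^p$ for $2\le p<\infty$.

Elements $q\in\Z$ act on $H^1\cap L^\infty$. Weak compactness and dominated convergence give
\begin{equation}\label{pair}
v_n\text{ bounded in }H^1\cap L^\infty,\quad v_n\to v\text{ a.e.}\quad\Longrightarrow\quad\langle q,v_n\rangle\to\langle q,v\rangle .
\end{equation}
We fix cutoffs $\chi_R\in C_c^\infty$ with $0\le\chi_R\le1$, $\chi_R=1$ on $\{|z|\le R\}$, and $\|\nabla\chi_R\|_{L^2}\to0$ as $R\to\infty$. Then $\int q:=\lim\langle q,\chi_R^2\rangle$ is a continuous linear functional on $\dot\Z$, and
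\begin{equation}\label{mass}
\int\M_0(\varphi)=\|\nabla\varphi\|_{L^2}^2,\qquad\varphi\in\dot H^1 .
\end{equation}

\subsection{Function spaces}
Set
\[
A=-(\partial^3+\dbar^3),\qquad K=\partial B+\dbar\bar B,\qquad A_E=A-\tfrac34EK .
\]
The linear flow $S(t)=e^{tA_E}$ has symbol $e^{it\omega}$, where
\[
\omega(\xi)=\tfrac14\Re(\xi_1+i\xi_2)^3\,\big(1-3E|\xi|^{-2}\big).
\]
Given a time interval $I$, we write $\|u\|_{U^p}$ and $\|u\|_{V^2}$ for the $L^2$-valued $U^p$ and $V^2$ norms of $1_IS(-t)u(t)$. Since $\omega$ is odd, these norms are invariant under complex conjugation. We use the following facts from \cite[Section 2]{HHK}.
\begin{enumerate}
\item $U^2\subset V^2\subset U^4\subset L^\infty L^2$.
\item Linear $L^4$ bounds for free solutions extend to $U^4$. Bilinear $L^2$ bounds extend to $U^2\times U^2$.
\item A linear map with norm at most $C_2$ on $U^2$ and at most $C_4\ge C_2$ on $U^4$ has norm $\lesssim C_2(1+\log(C_4/C_2))$ on $V^2$.
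\item For $F\in L^1L^2$, the integral $\T F=\int_0^tS(t-s)F(s)\,ds$ satisfies
\[
\|\T F\|_{U^2}\lesssim\sup\Big\{\Big|\int_I\int Fv\Big|:\ \|v\|_{V^2}\le1\Big\}.
\]
\end{enumerate}
For a partition of frequency space into squares $\Box$ we also have
\begin{equation}\label{orth}
\sum_\Box\|P_\Box u\|_{U^2}^2\lesssim\|u\|_{U^2}^2 .
\end{equation}
This is clear for atoms, and follows in general by Minkowski's inequality.

Let $X=X(I)$ consist of the functions $\phi\in C(I;H^1)$ for which
\[
\|\phi\|_X^2=\sum_\lambda\lambda^2\|\phi_\lambda\|_{U^2}^2<\infty .
\]
Bounded Fourier multipliers act on $X$, and
\begin{equation}\label{lin}
\|S(t)\phi_0+\T F\|_X\lesssim\|\phi_0\|_{H^1}+\|F\|_{L^1H^1}.
\end{equation}
In particular $C^1(I;H^\infty)\subset X(I)$ for compact $I$. In all the estimates below $I=[0,T]$ with $T\le1$, and the constants are uniform in $T$.

\subsection{Strichartz estimates}
For large $\lambda$, the phase $\lambda^{-3}\omega(\lambda\xi)$ on $|\xi|\sim1$ is a small smooth perturbation of $\frac14\Re(\xi_1+i\xi_2)^3$, whose Hessian is nondegenerate. Stationary phase gives $\|S(t)P_\lambda\|_{L^1\to L^\infty}\lesssim(\lambda|t|)^{-1}$. The $TT^*$ argument then yields
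\begin{equation}\label{L4}
\|u_\lambda\|_{L^4_{t,z}}\lesssim\lambda^{-1/4}\|u_\lambda\|_{U^4}.
\end{equation}
For bounded $\lambda$ this follows from Bernstein's inequality. The latter also gives \eqref{L4} with the constant $T^{1/4}\lambda^{1/2}$. Summing the smaller of the two bounds, we obtain
\begin{equation}\label{L4X}
\|\phi\|_{L^4L^\infty}\lesssim\|\phi\|_{L^4W^{1,4}}\lesssim T^{1/12}\|\phi\|_X .
\end{equation}

\subsection{Bilinear $L^2$ estimates}

\begin{lemma}\label{l:bi}
Let $\mu\ll\lambda$ and $0<\nu\lesssim\mu$. Suppose that $f$ is localized at frequency $\mu$, with Fourier support in a square of side $\nu$. Then
\begin{equation}\label{bi}
\|fg_\lambda\|_{L^2_{t,z}}\lesssim\nu^{1/2}\lambda^{-1}\|f\|_{U^2}\|g_\lambda\|_{U^2}.
\end{equation}
Either $U^2$ norm can be replaced by $V^2$ if the constant is replaced by $\nu^{1/4}\lambda^{-3/4}$.
\end{lemma}

\begin{proof}
It suffices to prove \eqref{bi} for free solutions. Split the Fourier support of $g_\lambda$ into $O(1)$ small squares, on each of which one partial derivative of $\omega$, say $\partial_1\omega$, has size $\sim\lambda^2$. For $\eta$ in the Fourier support of $f$ and $\zeta-\eta$ in this square, the function $\omega(\eta)+\omega(\zeta-\eta)$ is monotone in $\eta_1$, with derivative $\sim\lambda^2$. Use this function as a variable in place of $\eta_1$. Then Plancherel's theorem, and Cauchy-Schwarz in $\eta_2$, give \eqref{bi}.

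By \eqref{L4}, the same bound holds in $U^4\times U^4$ with constant $\nu^{-1/4}\lambda^{-1/4}$. The last claim follows from fact (3).
\end{proof}

Using \eqref{L4} when $\mu\sim\lambda$, we deduce that
\begin{equation}\label{bi2}
\|f_\mu g_\lambda\|_{L^2_{t,z}}\lesssim(\mu/\lambda)^{1/4}\lambda^{-1/2}\|f_\mu\|_{U^2}\|g_\lambda\|_{U^2},\qquad\mu\le\lambda,
\end{equation}
where either norm may be replaced by $V^2$. We also have the smoothing bound
\begin{equation}\label{smooth}
\|a\,\nabla^2b\|_{L^2_{t,z}}\lesssim\|a\|_X\|b\|_X .
\end{equation}
Indeed, for $\mu\ll\lambda$, \eqref{bi} bounds $a_\mu\nabla^2b_\lambda$ by $\mu^{-1/2}\|a\|_X\,\lambda\|b_\lambda\|_{U^2}$. These terms are summable in $\mu$ and almost orthogonal in $\lambda$. For $\mu\gtrsim\lambda$, \eqref{L4} gives the summable bound $\mu^{-5/4}\lambda^{3/4}\|a\|_X\|b\|_X$.

\section{The Discounted Miura Map}\label{s:miura}

\subsection{The linearization}
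The differential of $\M$ at $\phi$ is
\[
L_\phi=\Delta+2\nabla\phi\cdot\nabla-1 .
\]
Recall that $W^{2,4/3}\subset W^{1,4}\cap H^{3/2}\cap L^\infty$.

\begin{lemma}\label{l:L}
a) For each $\phi\in H^1$, the operator $L_\phi:W^{2,4/3}\to L^{4/3}$ is invertible. Its inverse depends analytically on $\phi$.

b) $\M$ is injective on $H^1\cap W^{1,4}$.
\end{lemma}

\begin{proof}
a) We have $\|\nabla\phi\cdot\nabla g\|_{L^{4/3}}\lesssim\|\nabla\phi\|_{L^2}\|g\|_{W^{2,4/3}}$. Approximating $\phi$ in $H^1$ by $\phi_n\in C_c^\infty$ shows that $L_\phi$ is a compact perturbation of $\Delta-1$. So it suffices to prove injectivity. If $L_\phi g=0$, then
\[
\int e^{2\phi_n}(|\nabla g|^2+g^2)=-\int e^{2\phi_n}g\,L_{\phi_n}g\to0,
\]
because $e^{2\phi_n}g$ is bounded in $L^4$ and $L_{\phi_n}g\to0$ in $L^{4/3}$. By Fatou's lemma $g=0$. Analyticity follows from the Neumann series.

b) Suppose $\M(\phi_1)=\M(\phi_2)$, and let $g=\phi_1-\phi_2$. Then
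\[
(\Delta-1)g=-\nabla(\phi_1+\phi_2)\cdot\nabla g\in L^{4/3}.
\]
Hence $g\in W^{2,4/3}$ and $L_{(\phi_1+\phi_2)/2}\,g=0$, so $g=0$.
\end{proof}

\begin{lemma}\label{l:smooth}
For each integer $s\ge2$, $\M:H^{s+2}\to H^s$ is a diffeomorphism.
\end{lemma}

\begin{proof}
The differential is a compact perturbation of $\Delta-1$. Its kernel lies in $W^{2,4/3}$, and so is trivial. Thus $\M$ is a local diffeomorphism, and it is injective by Lemma~\ref{l:L}.

Surjectivity follows by continuation along $\theta q$, $0\le\theta\le1$, once we bound $\phi$ in terms of $q=\M(\phi)$. The maximum principle gives $\|\phi\|_{L^\infty}\le\|q\|_{L^\infty}$. The function $v=e^\phi-1$ solves
\[
-\Delta v+(1+v)\log(1+v)=-q(1+v),
\]
with $1+v$ bounded above and away from zero. Testing with $v$ bounds it in $H^1$. Elliptic regularity then bounds $v$ and $\phi$ in $H^{s+2}$.
\end{proof}

\subsection{The equation for $\phi$}
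Write \eqref{NV} as $q_t=A_Eq+Q(q,q)$, where
\[
Q(a,b)=\tfrac34\big(\partial(aBb)+\dbar(a\bar Bb)\big).
\]
Let $\nabla\phi\in H^\infty$, and put $p=\partial\phi$, $m=\M_0(\phi)$ and
\[
N(\phi)=2\Re\big(3p\,B|p|^2-p^3\big).
\]
Bogdanov's Miura identity takes the form
\begin{equation}\label{bog}
(L_\phi+1)\big(A\phi+N(\phi)\big)=Am+Q(m,m).
\end{equation}
To verify it, set $V=m/4$, $w=BV=\partial p+B|p|^2$, $H=-\partial\dbar+V$ and $P=-\partial^3+3w\partial$. Since $\dbar w=\partial V$, we have
\[
[H,P]=(\partial^3V)-3w(\partial V)-3(\partial w)\partial\dbar .
\]
As $He^\phi=0$, this gives $HPe^\phi=(\partial^3V-3\partial(Vw))e^\phi$. On the other hand,
\[
H(e^\phi g)=-\tfrac14e^\phi(L_\phi+1)g,\qquad e^{-\phi}Pe^\phi=-\partial^3\phi-p^3+3pB|p|^2 .
\]
Combining these and taking real parts, we obtain \eqref{bog}.

Now let $q=m-\phi$, with $\phi\in C^1(I;H^\infty)$. Expanding $Q(q,q)$ and using \eqref{bog}, we find
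\begin{equation}\label{conj}
q_t-A_Eq-Q(q,q)=L_\phi\big(\phi_t-A_E\phi-N(\phi)\big)-G(\phi),
\end{equation}
where
\[
G(\phi)=N(\phi)-Q(\phi,m)-Q(m,\phi)+Q(\phi,\phi)-\tfrac34E\big(K|\nabla\phi|^2-2\nabla\phi\cdot\nabla K\phi\big).
\]
The last product is a divergence. Indeed, $K\phi=2\Re Bp$, $\dbar Bp=\partial p$ and $\partial\bar p=\dbar p$, so that
\begin{equation}\label{div}
\nabla\phi\cdot\nabla K\phi=4\Re\big(\partial(p^2+\bar pBp)-\dbar(pBp)\big).
\end{equation}
We use the right side as the definition when $\phi$ is rough.

By \eqref{conj} and Lemma~\ref{l:smooth}, smooth solutions of NV correspond exactly to smooth solutions of
\begin{equation}\label{phi}
\phi_t=A_E\phi+N(\phi)+L_\phi^{-1}G(\phi),\qquad\phi(0)=\phi_0 .
\end{equation}
For $G\in H^{-1}$ and $\nabla\phi\in L^2\cap L^4$, the last term is defined by the resolvent identity
\begin{equation}\label{res}
L_\phi^{-1}G=(\Delta-1)^{-1}G-2L_\phi^{-1}\big(\nabla\phi\cdot\nabla(\Delta-1)^{-1}G\big).
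\end{equation}

\section{Local Well-Posedness}\label{s:lwp}

\subsection{The cubic term}
We also write $N$ for the symmetric trilinear form associated to $N(\phi)$.

\begin{lemma}\label{l:tri}
a) We have $\|\T N(\phi_1,\phi_2,\phi_3)\|_X\lesssim\|\phi_1\|_X\|\phi_2\|_X\|\phi_3\|_X$.

b) If $\phi_*\in H^\infty$, then $\|\T N(S(t)\phi_*,S(t)\phi_*,\phi)\|_X\le C(\phi_*)T^{1/2}\|\phi\|_X$.
\end{lemma}

\begin{proof}
$N$ is a sum of terms $u_3Z(u_1u_2)$, where the $u_j$ are first derivatives of the arguments and $Z\in\{1,B,\bar B\}$.

a) By duality it suffices to sum the expressions
\[
I_{[\lambda]}=\lambda_4\Big|\int Z(P_{\lambda_1}u_1\,P_{\lambda_2}u_2)\,P_{\lambda_3}u_3\;v_{\lambda_4}\,dz\,dt\Big| .
\]
Here the sequences $a^j_\lambda=\|P_\lambda u_j\|_{U^2}$, $j\le3$, and $a^4_\lambda=\|v_\lambda\|_{V^2}$ are in $\ell^2$. We may assume that $\lambda_1\le\lambda_2$, and we write $\Pi=\prod_ja^j_{\lambda_j}$.

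\emph{A. The case $\lambda_4\lesssim\lambda_2$.} The $L^2$ bound for $Z$ and \eqref{bi2} give
\[
I_{[\lambda]}\lesssim\Big(\frac{\lambda_1}{\lambda_2}\Big)^{1/4}\Big(\frac{\min(\lambda_3,\lambda_4)}{\max(\lambda_3,\lambda_4)}\Big)^{1/4}\Pi .
\]
The sum is bounded by a product of two double sums, and Schur's test applies to each.

\emph{B. The case $\lambda_2\ll\lambda_4$.} Here $\lambda_3\sim\lambda_4=:\lambda$. Decompose $Z=\sum Z_\nu$ into homogeneous dyadic pieces, with $0<\nu\lesssim\lambda_2$. Their kernels are bounded in $L^1$. For each $\nu$, split $P_{\lambda_1}u_1$ and $P_{\lambda_2}u_2$ into frequency squares $\Box,\Box'$ of side $\nu$. Only pairs with $\operatorname{dist}(\Box,-\Box')\lesssim\nu$ contribute.

Write $Z_\nu$ as an average of translations. Pair the translated $\Box$ piece with $P_{\lambda_3}u_3$, and the translated $\Box'$ piece with $v_{\lambda_4}$. Lemma~\ref{l:bi}, Cauchy-Schwarz in $\Box$ and \eqref{orth} give
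\[
I_{[\lambda]}\lesssim\sum_{\nu\lesssim\lambda_2}\lambda\cdot\frac{\min(\nu,\lambda_1)^{1/2}}{\lambda}\cdot\frac{\nu^{1/4}}{\lambda^{3/4}}\,\Pi\lesssim\frac{\lambda_1^{1/2}\lambda_2^{1/4}}{\lambda^{3/4}}\,\Pi .
\]
We sum first in $\lambda_1\le\lambda_2\ll\lambda$, and then in $\lambda_3\sim\lambda_4$ by Cauchy-Schwarz.

b) By \eqref{lin} it suffices to bound each term in $L^2H^1$. If the rough factor is $u_3$, then $Z(u_1u_2)\in C^1(I;H^\infty)\subset X$, and \eqref{smooth} applies. Otherwise \eqref{smooth} bounds $u_1u_2$ in $L^2H^1$, while $u_3\in L^\infty W^{1,\infty}$.
\end{proof}

\subsection{The remainder}

\begin{lemma}\label{l:rem}
Let $\phi_0\in H^1$ and $M>0$. There are $\delta_0,C>0$, independent of $T\le1$, with the following property. On the set
\[
\{\phi\in X:\ \|\phi\|_X<M,\ \ \|\phi-\phi_0\|_{L^\infty H^1}<\delta_0\},
\]
the map $\phi\mapsto L_\phi^{-1}G(\phi)\in L^1H^1$ is analytic. Both the map and its differential are bounded by $CT^{1/12}$.
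\end{lemma}

\begin{proof}
We first claim that $G$ is a sum of bounded multilinear maps from $X$ to $L^{4/3}H^{-1}$. By \eqref{L4X}, $N(\phi)\in L^{4/3}_{t,z}\subset L^{4/3}H^{-1}$. In view of \eqref{div}, each remaining term is a first order operator applied to a product of one of the following types, up to $B$ and $\bar B$ acting on the factors.
\begin{itemize}
\item $\phi\,\nabla^2\phi$, which lies in $L^2_{t,z}$ by \eqref{smooth}.
\item $\phi\,|\nabla\phi|^2$, which lies in $L^4L^\infty\cdot L^2_{t,z}\subset L^{4/3}L^2$ by \eqref{L4X}.
\item $\phi\,\phi$ or $\nabla\phi\,\nabla\phi$, which lie in $L^2_{t,z}$ by \eqref{L4X}.
\end{itemize}
This proves the claim.

The first term in \eqref{res} is therefore bounded in $L^1H^1$ by $T^{1/4}\|G\|_{L^{4/3}H^{-1}}$. For the second,
\[
\|\nabla\phi\cdot\nabla(\Delta-1)^{-1}G\|_{L^1L^{4/3}}\lesssim\|\nabla\phi\|_{L^4_{t,z}}\|G\|_{L^{4/3}H^{-1}}\lesssim T^{1/12}\|\phi\|_X\|G\|_{L^{4/3}H^{-1}} .
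\]
For small $\delta_0$, the operator $L_{\phi(t)}^{-1}:L^{4/3}\to H^1$ is a power series in $\phi(t)-\phi_0$, which converges uniformly in $t$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:lwp}]
By the symmetry $(t,z)\to(-t,-z)$ we only consider $t\geq0$. Let $\mathcal N(\phi)=N(\phi)+L_\phi^{-1}G(\phi)$.

\emph{Existence and analyticity.} Given a small $\delta>0$, choose $\phi_*\in H^\infty$ with $\|\phi_*-\phi_0\|_{H^1}\le\delta$. For data $\tilde\phi_0$ within distance $\delta$ of $\phi_0$, we seek $\phi=S(t)\phi_*+h$ with
\[
h=S(t)(\tilde\phi_0-\phi_*)+\T\mathcal N(S(t)\phi_*+h),\qquad\|h\|_X\le C_1\delta .
\]
The constant $C_1$ is chosen so that the first term has norm at most $C_1\delta/2$. If $\delta$ and then $T$ are small, Lemma~\ref{l:rem} applies on this ball.

By Lemmas~\ref{l:tri} and \ref{l:rem}, the second term has norm at most $C(\phi_*)T^{1/12}$ at $h=0$. Its differential has norm at most
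\[
C(1+\|\phi_0\|_{H^1})\delta+C(\phi_*)T^{1/12}.
\]
Choosing first $\delta$, then $\phi_*$, then $T$, we obtain an analytic contraction. Its fixed point is analytic in $\tilde\phi_0$.

\emph{Uniqueness.} Let $\phi\in X$ be any solution with data $\phi_0$. We claim that $\|\T\mathcal N(\phi)\|_{X[0,T]}\to0$ as $T\to0$. For the remainder this is Lemma~\ref{l:rem}. The difference $\T(N(\phi)-N(P_{\le\lambda}\phi))$ is small for large $\lambda$, uniformly in $T$, by Lemma~\ref{l:tri}(a). Finally $N(P_{\le\lambda}\phi)\in L^\infty H^1$, which proves the claim.

Hence $\phi-S(t)\phi_*$ lies in the contraction ball for small $T$, and local uniqueness follows. Concatenating local solutions gives (i) and (ii).

\emph{Smooth data.} The flow commutes with translations. If $\phi_0\in H^\infty$, the map $h\mapsto\tau_h\phi_0\in H^1$ is smooth. By (ii), so is $h\mapsto\tau_h\phi\in C(I';H^1)$. Thus $\phi\in C(I;H^\infty)$, and the equation gives $\phi\in C^1(I;H^\infty)$. By \eqref{conj}, $\M(\phi)$ solves NV. Conversely, any smooth NV solution yields, by Lemma~\ref{l:smooth}, a smooth solution of \eqref{phi}, which lies in $X$. This proves (iii).

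\emph{Rough data.} Apply \eqref{smooth} with $a$ a time independent test function, and $b=\phi$ or $b=B\phi$. Together with \eqref{L4X}, this shows that $\phi\mapsto\M(\phi)$ and $\phi\mapsto B\M(\phi)$ are continuous from $X$ to $L^2_{loc}\cap L^2H^{-1}$. Approximating $\phi_0$ by smooth data, we can pass to the limit in \eqref{NV}. This proves (iv).

\emph{Separation.} By \eqref{L4X}, both $\phi(t)$ and $\tilde\phi(t)$ are in $W^{1,4}$ for almost every $t$. If $q(t)=\tilde q(t)$ at such a time, then $\phi(t)=\tilde\phi(t)$ by Lemma~\ref{l:L}(b). Uniqueness then gives $\phi_0=\tilde\phi_0$.
\end{proof}

\section{The Range of the Miura Map and the Canonical Solution}\label{s:range}

\subsection{A duality identity}
For real $s,w$ we have
\begin{equation}\label{leg}
\ell(s)-w(e^{2s}-1)=e^{2w}\ell(s-w)-k(w).
\end{equation}
Let $\phi\in H^1$ and $f\in C_c^\infty$. Integrating by parts, completing the square and using \eqref{leg}, we obtain
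\begin{equation}\label{dual}
J_{\M(\phi)}(f)+\F(\phi)=D(f,\phi):=\int e^{2f}|\nabla(f-\phi)|^2+e^{2\phi}\ell(f-\phi)\ \ge0 .
\end{equation}
Hence $\Lambda(\M(\phi))\le\F(\phi)<\infty$, with equality if and only if $\inf_fD(f,\phi)=0$. We call $\phi$ \emph{minimal} when equality holds.

Every bounded $\phi\in H^1$ is minimal, since it is the $H^1$ limit of uniformly bounded test functions. In particular, along any solution, $\phi(t)$ is minimal for almost every $t$.

The function $\ell$ decreases on $(-\infty,0]$, increases on $[0,\infty)$, and vanishes only at $0$. Therefore
\begin{equation}\label{ae}
D(f_j,\phi)\to0\quad\Longrightarrow\quad f_j\to\phi\ \text{ a.e. along a subsequence.}
\end{equation}
It follows that a potential $q$ has at most one minimal preimage. Indeed, if $f_j$ is a minimizing sequence for $J_q$, then $D(f_j,\phi)\to0$ for each such preimage $\phi$.

\subsection{Compactness}
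Weak limits of solutions to $\M(\phi)=q$ in general satisfy only $\M(\phi)\le q$. The next result rules out this loss for almost minimal sequences.

\begin{proposition}\label{p:comp}
Let $q\in\Z$ and $\phi_n\in H^1$. Suppose that $\M(\phi_n)\to q$ in distributions, and that $\limsup\F(\phi_n)\le\Lambda(q)<\infty$. Then $\phi_n$ converges in $H^1$ to a minimal preimage of $q$.
\end{proposition}

\begin{proof}
By the uniqueness just proved, we may pass to subsequences. For each $\epsilon>0$ we have
\begin{equation}\label{coer}
s^2\le C_\epsilon k(s)+\epsilon s^4 .
\end{equation}
Together with $\|\phi\|_{L^4}^4\lesssim\|\phi\|_{L^2}^2\|\nabla\phi\|_{L^2}^2$, this shows that $\phi_n$ is bounded in $H^1$. So we may assume that $\phi_n\to\phi$ weakly in $H^1$ and almost everywhere, and that
\[
|\nabla(\phi_n-\phi)|^2\rightharpoonup\mu,\qquad\|\nabla(\phi_n-\phi)\|_{L^2}^2\to\mu(\R^2)+\mu_\infty .
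\]
Here $\mu$ is a nonnegative measure and $\mu_\infty\ge0$ is a number. Then $q=\M(\phi)+\mu$, and so $\mu\in\Z$.

Apply \eqref{dual} to $\phi_n$ and let $n\to\infty$. Using Fatou's lemma for the last term in $D$, we get
\[
D(f,\phi)+\int e^{2f}d\mu+\mu_\infty\le J_q(f)+\Lambda(q),\qquad f\in C_c^\infty .
\]
Taking a minimizing sequence $f_j$ for $J_q$, we conclude that
\[
\mu_\infty=0,\qquad D(f_j,\phi)\to0,\qquad\int e^{2f_j}d\mu\to0 .
\]
By \eqref{ae} we may assume that $f_j\to\phi$ almost everywhere.

We now show that $\mu=0$. Fix $\chi\in C_c^\infty$ and $\kappa\ge1$, and let $v_j=\min(\kappa e^{f_j},1)$. Since
\[
|\nabla v_j|\le\kappa e^{f_j}|\nabla(f_j-\phi)|+|\nabla\phi|,
\]
the Lipschitz functions $\chi v_j^2$ are bounded in $H^1\cap L^\infty$. Also $\int\chi v_j^2\,d\mu\to0$. As $\mu\in\Z$, \eqref{pair} gives
\[
\langle\mu,\chi\min(\kappa e^\phi,1)^2\rangle=0 .
\]
The gradient of $\min(\kappa e^\phi,1)$ is at most $|\nabla\phi|$. So we can let $\kappa\to\infty$ and use \eqref{pair} again, to get $\langle\mu,\chi\rangle=0$.

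Thus $\nabla\phi_n\to\nabla\phi$ in $L^2$, $\M(\phi)=q$, and $\phi$ is minimal. Since $\limsup\F(\phi_n)\le\F(\phi)$, we have $k(\phi_n)\to k(\phi)$ in $L^1$. By \eqref{coer} and the $L^4$ bound, $\phi_n$ is tight in $L^2$. Hence it converges in $L^2$ as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:can}]
\emph{Parts (i)--(iii).} By \eqref{dual}, $\Lambda$ is finite on $\M(H^1)$. Conversely, suppose that $\Lambda(q_0)<\infty$, and let $q_n\in H^\infty$ be mollifications of $q_0$. Convexity and translation invariance give $\Lambda(q_n)\le\Lambda(q_0)$. Lower semicontinuity then gives $\Lambda(q_n)\to\Lambda(q_0)$.

The smooth preimage $\phi_n$ of $q_n$ is bounded, hence minimal, so $\F(\phi_n)=\Lambda(q_n)$. Proposition~\ref{p:comp} provides a minimal preimage of $q_0$. This proves (i) and (iii). Under \eqref{top} the same proposition shows that the minimal preimages converge in $H^1$. So (ii) follows from Theorem~\ref{t:lwp}(ii).

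\emph{Part (iv), Sobolev data.} Let $-1<s\le0$, which suffices. Write $q=q'+q''$ with $q'\in L^2\cap L^\infty$ and $q''$ small in $H^s$. Put $v=e^f-1$. We have $\ell(f)\ge\frac12v^2$ and $\|v^2\|_{H^{-s}}\lesssim\|v\|_{H^1}^2$. Therefore
\[
\int\big(|\nabla v|^2+\tfrac12\ell(f)\big)+\langle q'',2v+v^2\rangle\ge-1 .
\]
By \eqref{leg}, the remaining part of $J_q(f)$ is at least $-\frac12\int k(-2q')$. Thus the convex function $\Lambda$ is locally bounded on $H^s$, and hence continuous.

\emph{Part (iv), form bounds.} Suppose that $q\in\dot\Z$ and $H_q+W\ge0$. Apply this inequality to $\chi_Re^f$ and let $R\to\infty$, to obtain
\[
\int e^{2f}|\nabla f|^2+\langle q+W,e^{2f}-1\rangle+\int(q+W)\ge0 .
\]
By \eqref{leg} it follows that $\Lambda(q)\le\int(q+W)+\int k(W)<\infty$.

If $q\in\Z$ has compact support, then $q\in\dot\Z$. Suppose in addition that $H_q\ge-\kappa^2$. Take smooth functions with $\theta_1^2+\theta_2^2=1$, where $\theta_1\in C_c^\infty$ equals $1$ near the support of $q$. The IMS localization formula gives $H_q+W\ge0$ with $W=\kappa^2\theta_1^2+|\nabla\theta_1|^2+|\nabla\theta_2|^2$.

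Conversely, let $q=\M(\phi)$ and $v\in C_c^\infty$, and put $Y=\nabla v-v\nabla\phi$. Then
\[
\langle H_qv,v\rangle=\|Y\|_{L^2}^2-\int\phi v^2 .
\]
Split $\nabla\phi$ into a bounded part and a part which is small in $L^2$. The embedding $W^{1,4/3}\subset L^4$ on unit squares then gives $\|v\|_{L^4}^2\le C\|Y\|_{L^2}^2+C(\phi)\|v\|_{L^2}^2$. Splitting $\phi$ in the same way shows that $H_q$ is bounded below.
\end{proof}

\section{Non-Uniqueness}\label{s:non}

We begin with the basic computation. Let $\Psi>0$ be smooth in a punctured disc, with
\[
\Psi\sim\log(1/|z|),\qquad|\nabla\Psi|\lesssim|z|^{-1},\qquad\Delta\Psi/\Psi\in L^1 .
\]
Then $\log\Psi\in H^1$ near $0$. The flux of $\nabla\log\Psi$ through $|z|=r$ tends to zero with $r$. Hence
\begin{equation}\label{hidden}
\M_0(\log\Psi)=\Delta\Psi/\Psi\quad\text{in distributions, across the origin.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:non}]
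\emph{The data.} Let $\phi^*\in H^\infty$ be the smooth preimage of $q_0$. Let $\Gamma>0$ be the decaying fundamental solution of $1-\Delta$. For small $c>0$ and $a\in\R^2$, set
\[
f=\tau_a\log(1+c\Gamma).
\]
By dominated convergence, $\|f\|_{H^1}\to0$ as $c\to0$. By \eqref{hidden}, $\M_0(f)=\tau_a\big(c\Gamma/(1+c\Gamma)\big)$. The equation $\M(\phi^*+f+g)=q_0$ is equivalent to
\[
L_{\phi^*+f}\,g+|\nabla g|^2=-\M(f)-2\nabla\phi^*\cdot\nabla f .
\]
Since $\Gamma,\nabla\Gamma\in L^{4/3}$, the right side is $O(c)$ in $L^{4/3}$, uniformly in $a$. Also $\||\nabla g|^2\|_{L^{4/3}}\lesssim\|g\|_{W^{2,4/3}}^2$. By Lemma~\ref{l:L} and the contraction principle, there is a solution with $\|g\|_{W^{2,4/3}}\lesssim c$.

Set $\phi_0^a=\phi^*+f+g$. Since $g$ is bounded, $\phi^a_0$ is unbounded near $a$ and nowhere else. So these functions are distinct from each other and from $\phi^*$.

By Theorem~\ref{t:lwp}, the flow map into $C([-T,T];H^1)$ is defined and Lipschitz on an open ball $\mathcal U\subset H^1$ centered at $\phi^*$. Fix $c$ so small that $\phi_0^a\in\mathcal U$ for all $a$. Let $\phi^a$ be the corresponding solution, and $q^a=\M(\phi^a)$. By Theorem~\ref{t:lwp}(iv) and (v), these are distributional solutions with data $q_0$, and they differ as claimed.

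\emph{Convergence in $H^{-1}$.} Fix $a$, and let $\phi^n$ be the smooth solutions with data $P_{\le2^n}\phi_0^a$. They converge to $\phi^a$ in $C([-T,T];H^1)$. Near $a$ we have
\[
|\nabla^jf|\lesssim r^{-j}|\log r|^{-1},\qquad r=|z-a|,\quad j=1,2,
\]
while $g\in H^{3/2}$. Consequently $\|\tau_h\phi_0^a-\phi_0^a\|_{H^1}^2\lesssim|\log|h||^{-1}$ for small $h$.

The flow is Lipschitz on $\mathcal U$ and commutes with translations. So the same bound holds for $\phi^n(t)$ and $\phi^a(t)$, uniformly in $t$ and in large $n$. If $u$ is the gradient of any of these functions, averaging in $h$ gives
\[
\|P_{>\lambda}u\|_{L^2}^2\lesssim1/\log\lambda,\qquad\lambda\ge2 .
\]
Splitting $u$ at frequency $\lambda^{1/2}$ and using Bernstein's inequality, we obtain
\[
\|P_\lambda|u|^2\|_{H^{-1}}\lesssim\|P_{>\lambda^{1/2}}u\|_{L^2}^2+\lambda^{-1/2}\|u\|_{L^2}^2\lesssim1/\log\lambda .
\]
This is square summable over dyadic $\lambda$, so the high frequency tails of $|u|^2$ are uniformly small in $H^{-1}$. For fixed $\lambda$, the map $u\mapsto P_{\le\lambda}|u|^2$ is Lipschitz from bounded sets of $L^2$ to $H^{-1}$. Therefore $\M(\phi^n)\to q^a$ in $C([-T,T];H^{-1})$.
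\end{proof}

\section{Nonnegative Operators at Zero Energy}\label{s:glob}

We use two known results. The first is \cite[Theorem 1.4]{NPT}, restricted to the invariant class $u=2\dbar\varphi$ with $\varphi$ real. In this class mNV reads
\begin{equation}\label{mNV}
\varphi_t=A\varphi+N(\varphi).
\end{equation}

\begin{theorem}[Nachman-Perry-Tataru]\label{t:NPT}
Equation \eqref{mNV} generates a global flow on $\dot H^1$ modulo constants. The data to solution map is continuous into $C([-T,T];\dot H^1)$ for each $T$. The property $\nabla\varphi\in H^\infty$ is preserved, and $|D|^{1/4}\nabla\varphi\in L^4_{t,z}$.
\end{theorem}

By \eqref{bog}, $\M_0$ maps solutions with $\nabla\varphi\in H^\infty$ to smooth NV solutions.

The second result is due to Nachman-Regev-Tataru \cite[Theorem 1.1]{NRT}: for $b\in L^2$, the map $w\mapsto\dbar w+b\bar w$ is invertible from $\dot H^{1/2}$ to $\dot H^{-1/2}$. It gives the analogue of Theorem~\ref{t:lwp}(v).

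\begin{lemma}\label{l:sep}
If $\varphi^0,\varphi^1$ are distinct solutions of \eqref{mNV}, then $\M_0(\varphi^0(t))\ne\M_0(\varphi^1(t))$ for almost every $t$.
\end{lemma}

\begin{proof}
For almost every $t$, both gradients lie in $L^2\cap L^4$. Suppose that the potentials agree at such a time. Then $w=\partial(\varphi^0-\varphi^1)$ satisfies
\[
|\dbar w|\lesssim|\nabla(\varphi^0+\varphi^1)|\,|w| .
\]
Hence $\dbar w+b\bar w=0$ for some $b\in L^2$. Also $\dbar w\in L^{4/3}\subset\dot H^{-1/2}$, so $w\in\dot H^{1/2}$. Thus $w=0$, and the two solutions coincide.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:glob}]
a) If $q=\M_0(\varphi)$ then $\langle H_qv,v\rangle=\|\nabla v-v\nabla\varphi\|_{L^2}^2$. So $\M_0(\dot H^1)\subset\mathcal P$.

Let $q_0\in\mathcal P$. By Theorem~\ref{t:can}(iv), $\Lambda(q_0)<\infty$. Let $q_{0,n}$ be as in the statement. Such sequences exist, as mollification preserves $\mathcal P$. By Proposition~\ref{p:comp}, the smooth functions $\phi_n=\M^{-1}(q_{0,n})$ converge in $H^1$.

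The classical Allegretto-Piepenbrink theorem \cite[Theorem 2.12]{CFKS} provides a positive solution of $H_{q_{0,n}}\Psi=0$. Its logarithm $\varphi_n$ is smooth and solves $\M_0(\varphi_n)=q_{0,n}$. Testing with $\chi_R^2$ shows that $\nabla\varphi_n\in L^2$, and $\|\nabla\varphi_n\|_{L^2}^2=\int q_{0,n}$ by \eqref{mass}. By Harnack's inequality and interior estimates, $\nabla\varphi_n$ is bounded together with all its derivatives. The equation then gives $\nabla\varphi_n\in H^\infty$.

We claim that $\nabla\varphi_n$ is precompact in $L^2$. Normalize $\varphi_n$ to have mean zero on the unit disc, and put $w_n=e^{\varphi_n-\phi_n}$. By Trudinger's inequality and Rellich's theorem, $w_n^{\pm1}$ are precompact in $L^p_{loc}$ for all $p<\infty$. Moreover $\Delta w_n+2\nabla\phi_n\cdot\nabla w_n=-\phi_nw_n$. So for $\chi\in C_c^\infty$,
\[
L_{\phi_n}(\chi w_n)=w_n\big(-(1+\phi_n)\chi+2\nabla\chi\cdot\nabla\varphi_n+\Delta\chi\big),
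\]
which is bounded in $L^{4/3}$.

As $\phi_n$ converges in $H^1$, Lemma~\ref{l:L} shows that $w_n$ is bounded in $W^{2,4/3}_{loc}$. Hence $\nabla w_n$ is precompact in $L^3_{loc}$, and $\nabla\varphi_n=\nabla\phi_n+w_n^{-1}\nabla w_n$ is precompact in $L^2_{loc}$. Any limit point $\nabla\varphi\in L^2$ satisfies $\M_0(\varphi)=q_0$. By \eqref{mass},
\[
\|\nabla\varphi\|_{L^2}^2=\int q_0=\lim\|\nabla\varphi_n\|_{L^2}^2 ,
\]
so the convergence holds in $L^2$. This proves the claim, and also that $q_0\in\M_0(\dot H^1)$.

By Theorem~\ref{t:NPT} the smooth NV solutions are global. Along a subsequence they converge to $\M_0(\varphi(t))$ in $C([-T,T];\dot\Z)$, for all $T$. By Theorem~\ref{t:can}(ii), this limit agrees with the canonical solution on the lifespan of the latter. Lemma~\ref{l:sep} then shows that $\varphi$ depends neither on the subsequence nor on the approximating sequence. This proves (a).

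b) Let $\Psi_0$ be smooth, radial and positive, equal to $1$ near the origin and to $\log|z|$ for large $|z|$. Then $q_0=\Delta\Psi_0/\Psi_0\in C_c^\infty$. Away from the origin, a second positive solution of $H_{q_0}\Psi=0$ is
\[
\Psi_1(z)=\Psi_0(z)\int_{|z|}^\infty\frac{dr}{r\,\Psi_0(r)^2}.
\]
It equals $\log(1/|z|)+\mathrm{const}$ near the origin, and $1$ for large $|z|$. Both functions $\varphi^j=\log\Psi_j$ lie in $\dot H^1$. By \eqref{hidden}, $\M_0(\varphi^0)=\M_0(\varphi^1)=q_0$, so $\M_0$ is not injective.

For $j=0,1$, the potentials $\M_0(P_{\le2^n}\varphi^j)\in\mathcal P\cap H^\infty$ converge to $q_0$ in $\dot\Z$. By Theorem~\ref{t:NPT}, the corresponding smooth solutions converge to $\M_0(\varphi^j(t))$. By Lemma~\ref{l:sep}, these two limits differ at almost every time.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ADP} B. Abdellaoui, A. Dall'Aglio and I. Peral, \emph{Some remarks on elliptic problems with critical growth in the gradient}, J. Differential Equations 222 (2006).
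\bibitem{AG} J. Adams and A. Gr\"unrock, \emph{Low regularity local well-posedness for the zero energy Novikov-Veselov equation}, SIAM J. Math. Anal. 55 (2023).
\bibitem{An} Y. Angelopoulos, \emph{Well-posedness and ill-posedness results for the Novikov-Veselov equation}, Commun. Pure Appl. Anal. 15 (2016).
\bibitem{Bo} L. V. Bogdanov, \emph{Veselov-Novikov equation as a natural two-dimensional generalization of the Korteweg-de Vries equation}, Theoret. and Math. Phys. 70 (1987).
\bibitem{CCR} A. Chapouto, S. Correia and J. P. Ramos, \emph{Local well-posedness for the Novikov-Veselov equation at subcritical regularity}, arXiv:2611.18046.
\bibitem{CM} D. Cioranescu and F. Murat, \emph{Un terme \'etrange venu d'ailleurs}, Coll\`ege de France Seminar, Vol. II, Pitman, 1982.
\bibitem{CFKS} H. Cycon, R. Froese, W. Kirsch and B. Simon, \emph{Schr\"odinger operators}, Springer, 1987.
\bibitem{Fr} J. Frehse, \emph{A discontinuous solution of a mildly nonlinear elliptic system}, Math. Z. 134 (1973).
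\bibitem{GN} P. G. Grinevich and R. G. Novikov, \emph{Faddeev eigenfunctions for point potentials in two dimensions}, Phys. Lett. A 376 (2012).
\bibitem{HHK} M. Hadac, S. Herr and H. Koch, \emph{Well-posedness and scattering for the KP-II equation in a critical space}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009); erratum, 27 (2010).
\bibitem{JMV} B. Jaye, V. Maz'ya and I. Verbitsky, \emph{Existence and regularity of positive solutions of elliptic equations of Schr\"odinger type}, J. Anal. Math. 118 (2012).
\bibitem{KM} A. Kazeykina and C. Mu\~noz, \emph{Dispersive estimates for rational symbols and local well-posedness of the nonzero energy NV equation}, J. Funct. Anal. 270 (2016); II, J. Differential Equations 264 (2018).
\bibitem{KV} R. Killip and M. Vi\c san, \emph{KdV is well-posed in $H^{-1}$}, Ann. of Math. 190 (2019).
\bibitem{MP} M. Music and P. Perry, \emph{Global solutions for the zero-energy Novikov-Veselov equation by inverse scattering}, Nonlinearity 31 (2018).
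\bibitem{NPT} A. Nachman, P. Perry and D. Tataru, \emph{Large data global well-posedness for the modified Novikov-Veselov system}, arXiv preprint, November 2025.
\bibitem{NRT} A. Nachman, I. Regev and D. Tataru, \emph{A nonlinear Plancherel theorem with applications to global well-posedness for the defocusing Davey-Stewartson equation and to the inverse boundary value problem of Calder\'on}, Invent. Math. 220 (2020).
\bibitem{NV} S. P. Novikov and A. P. Veselov, \emph{Finite-zone, two-dimensional, potential Schr\"odinger operators. Explicit formula and evolution equations}, Soviet Math. Dokl. 30 (1984).
\bibitem{P} P. Perry, \emph{Miura maps and inverse scattering for the Novikov-Veselov equation}, Anal. PDE 7 (2014).
\bibitem{S} T. Schottdorf, \emph{Global existence without decay}, Ph.D. thesis, Universit\"at Bonn, 2013.
\bibitem{TT} I. A. Taimanov and S. P. Tsarev, \emph{Blowing up solutions of the Novikov-Veselov equation}, Dokl. Math. 77 (2008).
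\end{thebibliography}
\end{document}
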